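\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Controllability of semilinear heat equations]{Global controllability for multidimensional heat equations with arbitrary nonlinearities of growth $|u|\log^2|u|$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the semilinear heat equation in a bounded domain of $\R^n$, $n\ge2$, is globally approximately controllable and globally exactly controllable to bounded trajectories, in any time and from any open set, whenever the nonlinearity $f(u)$ is locally Lipschitz and grows at most like $|u|\log^2|u|$. Nothing is assumed about the sign or the symmetry of $f$, or about the growth of $f'$. The exponent $2$ is optimal. For $n\geq 2$, this closes the gap between the exponents $3/2$ and $2$ left open by Fern\'andez-Cara and Zuazua. The proof combines a lifting argument, which moves the nonlinearity into the leading coefficients, with a splitting by mollification.
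\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the global controllability of the semilinear heat equation
\begin{equation}\label{eq:main}
\left\{
\begin{aligned}
\partial_tu-\Delta u+f(u)&=h\one_\omega &&\text{in }(0,T)\times\Omega,\\
u&=0&&\text{on }(0,T)\times\partial\Omega,\\
u(0)&=u_0&&\text{in }\Omega.
\end{aligned}\right.
\end{equation}
Here $\Omega\subset\R^n$ is a bounded connected open set of class $C^2$, $\omega\subset\Omega$ is a nonempty open set, $h$ is the control, and $f:\R\to\R$ is locally Lipschitz. The equation is called globally null controllable in time $T$ if every $u_0$ can be steered to $u(T)=0$. It is called globally approximately controllable if every $u_0$ can be steered arbitrarily close to every target. When $f$ is superlinear, the free solution may blow up, and a control acting only in $\omega$ has to prevent this everywhere in $\Omega$. The basic question is how fast $f$ may grow before controllability is lost.

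We first recall what is known. Null controllability of the linear heat equation is due to Lebeau and Robbiano \cite{LR95} and to Fursikov and Imanuvilov \cite{FI96}. Fern\'andez-Cara \cite{F97} treated nonlinearities with $f(y)=o(|y|\log|y|)$. Fern\'andez-Cara and Zuazua \cite{FZ00} proved null and approximate controllability in any time when $f(0)=0$ and
\[
f(y)=o\big(|y|\log^{3/2}|y|\big)\qquad\text{as }|y|\to\infty .
\]
Barbu \cite{B00} obtained null controllability independently under a sign condition. In the other direction, it is shown in \cite[Theorem 1.1]{FZ00} that null controllability fails in every time for
\begin{equation}\label{eq:counter}
f(y)=\int_0^{|y|}\log^p(1+\tau)\,d\tau,\qquad p>2,
\end{equation}
as soon as $\Omega\setminus\overline\omega\neq\emptyset$. See \cite{AT02} for a negative result with dissipative $f$. The case of growth $|y|\log^p|y|$ with $3/2\le p\le2$ was posed as an open problem in \cite{FZ00}.

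The closest earlier work on this problem is by Le Balc'h \cite{LB20}. He proved null controllability in sufficiently large time for a class of nonlinearities satisfying a sign condition, which includes $\pm|y|\log^p(2+|y|)$ with $3/2\le p<2$. Small times, the nonlinearity $-y\log^p(1+|y|)$, and the function \eqref{eq:counter} with $p=2$ are listed there as open cases.

The exponent $3/2$ comes from writing $f(u)=Vu$ and regarding $V$ as a bounded potential. Carleman estimates then give a control cost with the factor $\exp(C\|V\|_\infty^{2/3})$, and for systems this factor cannot be improved \cite{DZZ08}. Better exponents are available for regular potentials. Zhu and Zhuge \cite{ZZ24} obtained them for heat equations with Lipschitz potentials. Recently, Teng, Wang and Zhu \cite{TWZ26} proved three-ball inequalities for elliptic equations with H\"older continuous lower order terms; see \cite{BG26} for parabolic equations. Their proof rests on two devices. A rough term is split by mollification, and the two pieces are handled by different methods. A large lower order term is moved into the leading coefficients by lifting the equation to more variables.

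Under a growth condition alone, the potential $f(u)/u$ has no useful H\"older bound. We therefore work with the nonlinear equation itself. Assume that
\begin{equation}\label{eq:growth}
|f(y)|\le M(1+|y|)\log^2(2+|y|)\qquad\text{for all }y\in\R,
\end{equation}
where $M$ is an arbitrary positive constant. Let $C_0(\Omega)$ be the space of continuous functions on $\overline\Omega$ that vanish on $\partial\Omega$. Our main result is the following.

\begin{theorem}\label{thm:approx}
Let $n\ge2$, and let $f$ be locally Lipschitz and satisfy \eqref{eq:growth}. For every $T>0$, $u_0\in L^\infty(\Omega)$, $u_1\in C_0(\Omega)$ and $\gamma>0$, there is $h\in L^\infty((0,T)\times\omega)$ such that the solution of \eqref{eq:main} exists and is bounded on $[0,T]$, and
\[
\|u(T)-u_1\|_{L^\infty(\Omega)}\le\gamma .
\]
\end{theorem}

Together with the classical local theory, Theorem \ref{thm:approx} gives exact controllability.

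\begin{corollary}\label{cor:null}
Let $n$ and $f$ be as in Theorem \ref{thm:approx}, and let $T>0$. Let $\bar u$ be a bounded solution of \eqref{eq:main} on $[0,T]$, with some bounded initial value and some bounded control. Then for every $u_0\in L^\infty(\Omega)$ there is $h\in L^\infty((0,T)\times\omega)$ such that the solution of \eqref{eq:main} is bounded and $u(T)=\bar u(T)$. In particular, if $f(0)=0$, then \eqref{eq:main} is globally null controllable in every time $T>0$.
\end{corollary}

By the example \eqref{eq:counter}, the exponent $2$ in \eqref{eq:growth} cannot be increased. Thus the problem of Fern\'andez-Cara and Zuazua has a positive answer on the whole range $3/2\le p\le2$ when $n\ge2$. Our construction uses oscillations along a sphere, so it does not cover $n=1$.

Theorem \ref{thm:approx} is deduced from a local statement. A control in a ball can produce an almost instantaneous jump of the state slightly outside the ball. The essential point is that the distance gained does not depend on the size of the state or of the jump. We fix $q=n+3$ from now on.

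\begin{theorem}\label{thm:jump}
Let $n$ and $f$ be as in Theorem \ref{thm:approx}. Let $B=B_r(\bar x)$ with $B_{2r}(\bar x)\subset\Omega$, and let $x_0\in\partial B$. There is $r_0=r_0(n,M,r)\in(0,r)$ with the following property. For every $u_0\in C_0(\Omega)$, $\varphi\in C_c^\infty(B_{r_0}(x_0))$ and $\gamma>0$, there are $T\in(0,\gamma)$ and $h\in L^q((0,T)\times B)$ such that the solution of \eqref{eq:main}, with $B$ in place of $\omega$, is bounded on $[0,T]$ and
\[
\|u(T)-u_0-\varphi\|_{L^\infty(\Omega)}\le\gamma .
\]
\end{theorem}

Let us describe the proof. In a cap of depth $d$ outside $B$, we create for a short time a large solution resembling $e^{kx_1}\cos kx_2$. Its amplitude reaches about $e^{kd}$. By \eqref{eq:growth}, the nonlinear term is at most $CMd^2$ times the size of the second derivatives, whatever $k$ is. This is the source of the exponent $2$. Such a solution has no critical points, so we can perturb it by moving its level sets while keeping its values. The nonlinearity then becomes a fixed function, which is never differentiated, and its effect is carried by the leading coefficients. After we lift the fast phase $kx_2$ to a new variable $\theta$, these coefficients are rough in two variables and analytic in all the others. To solve the linearized equation, we split the source by a mollification in the analytic variables. The mollified piece is entire, and we remove it by solving sideways towards $B$. The other piece is absorbed by dissipation. The resulting correction grows more slowly than the large solution, which allows us to close the nonlinear argument.

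The lifting and the splitting loosely resemble those of \cite{TWZ26}, although we use neither the frequency function nor the estimates of that paper. Several other ingredients have a history. Controlling near a large trajectory that starts and ends at zero is Coron's return method \cite{C07}. Moving level sets is a form of the hodograph transform \cite{KN77}. Norms with a shrinking radius of analyticity come from the Cauchy--Kowalevski theory \cite{N72}, and stopping an iteration at an exponentially small error is familiar from averaging \cite{N84}. Sideways solutions were used for the local control of analytic semilinear heat equations in \cite{LR20}, and the separate treatment of low and high frequencies goes back to \cite{LR95}. Building controls out of fast jumps follows the saturation method \cite{AS05,GHM18}.

The paper has five further sections. Section \ref{sec:lift} introduces the lifting and constructs the large solution. Section \ref{sec:lin} solves the linearized equation. Theorem \ref{thm:jump} is proved in Section \ref{sec:jump}, and Theorem \ref{thm:approx} and Corollary \ref{cor:null} in Section \ref{sec:global}. The Appendix contains the proofs of three standard lemmas. We write $P=\partial_t-\Delta$, and $W^{2,1}_q$ is the usual parabolic Sobolev space. Since $q>n+2$, weak convergence in $W^{2,1}_q$ on a bounded Lipschitz cylinder implies uniform convergence of the functions and of their spatial gradients. In Sections \ref{sec:lift}--\ref{sec:jump}, the constants $C$ and $c$ depend only on $n$, while $C_\eps$ may also depend on the parameter $\eps$.

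\section{Lifting and an oscillating reference solution}\label{sec:lift}

This section constructs a large approximate solution with an exponentially small error. We use three parameters, chosen in the following order. The number $\eps>0$ is small in terms of $n$ and $M$ only, and $1/\eps$ is an integer. The integer $L\ge3$ is large. Finally, $k$ is a multiple of $\eps^{-5}$ that is large in terms of everything else. Set
\[
R=\eps k,\qquad \rho=\eps^2k,\qquad\lambda=\eps^5k,\qquad K=(0,\lambda)\times(-\rho,\rho)^n .
\]
Points of $K$ are written $(s,\eta)$, with $\eta=(\eta_0,\eta')$ and $\eta'=(\eta_2,\dots,\eta_n)$. The time variable is $\eta_0$ and the space variables are $(s,\eta')$. Let
\[
D_1=\partial_s,\qquad D_j=\partial_{\eta_j}\ \ (j\ne1),\qquad D=(D_1,\dots,D_n),\qquad H=D_0-\sum_{j=1}^nD_j^2 .
\]
For a displacement $\xi:K\to\R^n$, define
\[
\Psi_\xi(s,\eta)=(t,x)=\Big(k^{-2}\eta_0,\ k^{-1}\big((s,\eta')+\xi(s,\eta)\big)\Big).
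\]
With $J=I+D\xi$ and $(a_{ij})=J^{-1}J^{-T}$, we put
\begin{equation}\label{eq:calP}
H_\xi=D_0-\sum_{i,j=1}^na_{ij}D_iD_j,\qquad
\mathcal P(\xi,U)=H_\xi U-(J^{-T}DU)\cdot H_\xi\xi .
\end{equation}
This is the heat operator in the new coordinates, as the next lemma states. Its proof is in the Appendix.

\begin{lemma}\label{lem:chain}
Let $\xi,U\in W^{2,1}_q(K)$ and $|D\xi|\le1/2$. Then $\Psi_\xi$ is a homeomorphism of $K$ onto an open set, $V=U\circ\Psi_\xi^{-1}$ is locally in $W^{2,1}_q$, and
\[
(\nabla V)\circ\Psi_\xi=kJ^{-T}DU,\qquad (PV)\circ\Psi_\xi=k^2\mathcal P(\xi,U).
\]
\end{lemma}

Hence $PV+f(V)=0$ is equivalent to $\mathcal P(\xi,U)+k^{-2}f(U)=0$. We shall prescribe $U$ and solve for $\xi$.

We now perform the lifting. A \emph{lifted function} is a function of $(s,\theta,\eta)$, where $\theta\in\mathbb T=\R/2\pi\mathbb Z$. On lifted functions we set $D_2=\partial_\theta+\partial_{\eta_2}$ and leave the other $D_j$ unchanged. Then restriction to $\theta=\eta_2$ commutes with every $D_j$. We use the same letter for a lifted function and its restriction. On lifted functions,
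\begin{equation}\label{eq:Hsplit}
H=-\Delta_0+H_1,\qquad \Delta_0=\partial_s^2+\partial_\theta^2,\qquad
H_1=\partial_{\eta_0}-2\partial_\theta\partial_{\eta_2}-\Delta_{\eta'} .
\end{equation}
Our profile is
\[
U_0=e^{s-L}\cos\theta,\qquad DU_0=e^{s-L}\ee,\qquad \ee=(\cos\theta,-\sin\theta,0,\dots,0).
\]
Since $HU_0=0$, the part of $\mathcal P(\xi,U_0)$ that is linear in $\xi$ equals
\[
2\sum_{i,j}D_i\xi^j\,D_iD_jU_0-DU_0\cdot H\xi=-H(DU_0\cdot\xi).
\]
Therefore
\begin{equation}\label{eq:expand}
e^{L-s}\mathcal P(\xi,U_0)=\mathcal L\xi+Q(\xi),\qquad
\mathcal L\xi=e^{-s}\Delta_0(e^s\ee\cdot\xi)-H_1(\ee\cdot\xi).
\end{equation}
Note that $\mathcal L\xi$ involves only derivatives of $\xi$. By \eqref{eq:calP}, the remainder has the form
\begin{equation}\label{eq:Q}
Q(\xi)=Q_0(\theta,D\xi)+Q_1(\theta,D\xi)\cdot(D_0\xi,D^2\xi).
\end{equation}
Here $Q_0$ and $Q_1$ are linear combinations of $\cos\theta$ and $\sin\theta$, whose coefficients are fixed analytic functions of $D\xi$ near $0$, and $Q_0=O(|D\xi|^2)$, $Q_1=O(|D\xi|)$.

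For a function $a$ on $(0,\lambda)\times\mathbb T$ and $\mu\ge0$, let
\[
|a|_\mu=\max_{\ell=0,\dots,\lambda-1}e^{-\mu\ell}\|a\|_{L^q((\ell,\ell+1)\times\mathbb T)} .
\]
We define $|a|_{\mu,\infty}$ and $|a|_{\mu,2}$ in the same way, with $L^\infty$ and $W^{2,q}$ in place of $L^q$. Write $\nabla_0=(\partial_s,\partial_\theta)$. The following lemma is proved in the Appendix by Fourier series in $\theta$.

\begin{lemma}\label{lem:green}
There are linear operators $G_0$ and $G$, preserving real-valued functions, such that $\Delta_0G_0g=g$ and $e^{-s}\Delta_0(e^s\ee\cdot Gg)=g$ on $(0,\lambda)\times\mathbb T$. They satisfy
\begin{equation}\label{eq:G0}
|G_0g|_{1/4,2}\le C|g|_{1/4}
\end{equation}
and, for all $0\le\mu\le1/2$,
\begin{equation}\label{eq:G}
|\nabla_0Gg|_{\mu,\infty}+|\nabla_0^2Gg|_\mu\le C|g|_\mu,\qquad
|Gg(s,\theta)|\le C\min\{1+s,\mu^{-1}\}e^{\mu s}|g|_\mu .
\end{equation}
\end{lemma}

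The displacement will be a correction of
\[
\xi_*=\Big(k^{-1}\sum_j\eta_j^2-\frac\lambda2\Big)e_1 ,\qquad e_1=(1,0,\dots,0),
\]
which bends the surfaces $s=\text{const}$ into paraboloids that first advance and then retreat. For $\eta\in\mathbb C^n$, let $|\eta|_\infty=\max_j|\eta_j|$.

\begin{proposition}\label{prop:ref}
There is a real lifted displacement $\xi_0$, polynomial in $\eta$ with coefficients in $W^{2,q}((0,\lambda)\times\mathbb T)$, such that
\begin{equation}\label{eq:xi0}
|D\xi_0|_{0,\infty}+|D_0\xi_0|_{0,\infty}+|D^2\xi_0|_0\le C\eps,\qquad |\xi_0-\xi_*|\le C\eps(1+s)
\end{equation}
for all complex $\eta$ with $|\eta|_\infty\le R/e$. The error
\begin{equation}\label{eq:E}
\mathcal E=\mathcal P(\xi_0,U_0)+k^{-2}\one_{\{s>2L+1\}}f(U_0)
\end{equation}
is holomorphic in $\eta$ and satisfies $|\mathcal E|_0\le e^{-\lambda}$ for $|\eta|_\infty\le2\rho$.
\end{proposition}

\begin{proof}
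For a power series $a=\sum_\alpha a_\alpha(s,\theta)\eta^\alpha$, define
\[
\tn a=\sum_\alpha R^{|\alpha|}|a_\alpha|_{|\alpha|/\lambda},\qquad
\tn a_\infty=\sum_\alpha R^{|\alpha|}|a_\alpha|_{|\alpha|/\lambda,\infty}.
\]
The weights are multiplicative, so $\tn{ab}\le\tn a_\infty\tn b$ and $\tn{ab}_\infty\le\tn a_\infty\tn b_\infty$. Also $\tn a\le C\tn a_\infty$. Since $s\le\lambda$, lowering the index $\mu$ by $1/\lambda$ increases $|\cdot|_\mu$ by at most a factor $e$. This has two consequences, for either norm. First,
\begin{equation}\label{eq:eval}
|a_\alpha\eta^\alpha|_0\le\big(e|\eta|_\infty/R\big)^{|\alpha|}\,\tn{a_\alpha\eta^\alpha}.
\end{equation}
Second, a derivative $\partial_{\eta_j}$ multiplies the norm of a monomial of degree $|\alpha|$ by at most $e|\alpha|/R$.

Put $[\xi]=\tn{D\xi}_\infty+\tn{D_0\xi}_\infty+\tn{D^2\xi}$. Let $g$ be a polynomial in $\eta$ of degree at most $\lambda/2$, and let $G$ act on its coefficients. We apply \eqref{eq:G} with $\mu=|\alpha|/\lambda\le1/2$. The loss $\mu^{-1}=\lambda/|\alpha|$ is compensated by the factor $e|\alpha|/R$, and we get
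\[
\tn{\partial_\eta Gg}_\infty+\tn{\partial_\eta\nabla_0Gg}_\infty+\tn{\partial_\eta^2Gg}_\infty\le C\frac\lambda R\tn g=C\eps^4\tn g .
\]
Together with the first estimate in \eqref{eq:G}, this gives
\begin{equation}\label{eq:Gg}
[Gg]\le C\tn g,\qquad \tn{H_1(\ee\cdot Gg)}\le C\eps^4\tn g .
\end{equation}
By \eqref{eq:Q} and the product inequalities,
\begin{equation}\label{eq:Qlip}
\tn{Q(\xi)-Q(\tilde\xi)}\le C([\xi]+[\tilde\xi])[\xi-\tilde\xi]\qquad\text{if }[\xi],[\tilde\xi]\le c .
\end{equation}
We also have $[\xi_*]+\tn{\mathcal L\xi_*}\le CR/k=C\eps$. The function
\[
\phi=k^{-2}e^{L-s}\one_{\{s>2L+1\}}f(U_0)
\]
does not depend on $\eta$. By \eqref{eq:growth},
\[
\tn\phi=|\phi|_0\le CMk^{-2}\lambda^2=CM\eps^{10}\le\eps .
\]
This is the only place in the paper where \eqref{eq:growth} is used.

We look for $\xi_0=\xi_*+Gg$. By \eqref{eq:expand}, $e^{L-s}\mathcal E=g-\Phi(g)$, where
\[
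\Phi(g)=-\phi-\mathcal L\xi_*+H_1(\ee\cdot Gg)-Q(\xi_*+Gg).
\]
Let $\Phi_1(g)$ be the sum of the terms of $\Phi(g)$ of degree at most $\lambda/2$. Truncation does not increase $\tn\cdot$. By \eqref{eq:Gg} and \eqref{eq:Qlip}, for a suitable $C_1=C_1(n)$ and small $\eps$, the map $\Phi_1$ is a contraction of the ball $\tn g\le C_1\eps$ in the space of real polynomials of degree at most $\lambda/2$. Moreover, $\tn{\Phi(g)}\le C_1\eps\le1$ on this ball. Let $g$ be the fixed point. Then \eqref{eq:xi0} follows from \eqref{eq:Gg}, \eqref{eq:eval}, and \eqref{eq:G} with $\mu=0$.

Finally, $g-\Phi(g)=\Phi_1(g)-\Phi(g)$ contains only terms of degree greater than $\lambda/2$. For $|\eta|_\infty\le2\rho$, inequality \eqref{eq:eval} yields $|\mathcal E|_0\le e^\lambda(2e\eps)^{\lambda/2}\le e^{-\lambda}$.
\end{proof}

\section{Solvability of the linearized equation by mollification}\label{sec:lin}

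In this section we perturb the pair $(\xi_0,U_0)$ and construct a right inverse of the linearized operator. Let $\mathcal Q$ range over the unit cubes with integer vertices contained in $K$, and let $\ell(\mathcal Q)$ be the left endpoint of the $s$-interval of $\mathcal Q$. For $g\in L^q(K)$ and $z\in W^{2,1}_q(K)$, set
\[
\|g\|_{X_\mu}=\sup_{\mathcal Q}e^{-\mu\ell(\mathcal Q)}\|g\|_{L^q(\mathcal Q)},\qquad
\|z\|_{Y_\mu}=\sup_{\mathcal Q}e^{-\mu\ell(\mathcal Q)}\|z\|_{W^{2,1}_q(\mathcal Q)} .
\]
The spaces $X_\mu(\R^{1+n})$ and $Y_\mu(\R^{1+n})$ are defined by using all unit cubes with integer vertices. Let
\[
\mathcal U_d=\{\eta\in\mathbb C^n:\ \operatorname{dist}(\eta_j,[-\rho,\rho])<d\text{ for all }j\}.
\]
If a lifted function $a$ is holomorphic in $\eta\in\mathcal U_2$, then its restriction to $\theta=\eta_2$ satisfies
\begin{equation}\label{eq:restr}
\|a\|_{X_\mu}\le C\sup_{\eta\in\mathcal U_2}|a|_\mu,\qquad
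\|a\|_{Y_\mu}\le C\sup_{\eta\in\mathcal U_2}|a|_{\mu,2}.
\end{equation}
Indeed, expand $a$ in a Taylor series in $\eta$ at the center of a cube. The coefficients are functions of $(s,\theta)$, and by Cauchy's inequalities their norms decay like $2^{-|\alpha|}$. We may then set $\theta=\eta_2$ and differentiate term by term.

Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Let $\beta(s)=\chi(s-2L)$. To a scalar function $z$ we associate
\begin{equation}\label{eq:pert}
\xi_z=\xi_0-\beta e^{L-s}z\,\ee,\qquad U_z=U_0+(1-\beta)z .
\end{equation}
Thus $z$ changes the values of the solution where $s\le2L$, and it moves the level sets where $s\ge2L+1$.

\begin{lemma}\label{lem:lin}
We have
\begin{equation}\label{eq:lin}
\mathcal P(\xi_z,U_z)=\mathcal P(\xi_0,U_0)+(H+\mathcal B)z+\mathcal R(z),
\end{equation}
where $\mathcal B=b_0D_0+\sum_{i,j\ge1}b_{ij}D_iD_j+\sum_{i\ge1}c_iD_i+c_0$. The coefficients are real lifted functions, holomorphic for $|\eta|_\infty<R/e$, and there
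\begin{equation}\label{eq:B}
|b_0|_{0,\infty}+|b_{ij}|_{0,\infty}+|c_i|_0+|c_0|_0\le C\eps .
\end{equation}
If $\|z\|_{Y_{1/4}}\le c$, then $\|\mathcal R(z)\|_{X_0}\le C\|z\|_{Y_{1/4}}^2$. On this ball, $\mathcal R$ is weakly sequentially continuous from $W^{2,1}_q(K)$ to $L^q(K)$.
\end{lemma}

\begin{proof}
Since $\mathcal P$ is linear in $U$, the part of $\mathcal P(\xi_z,U_z)$ that is linear in $z$ equals
\[
\mathcal P(\xi_0,(1-\beta)z)+\partial_\xi\mathcal P(\xi_0,U_0)\big[-\beta e^{L-s}z\,\ee\big].
\]
In the second term, the factor $e^{L-s}$ cancels the factor $e^{s-L}$ of $U_0$. If the derivatives of $\xi_0$ are replaced by zero, the sum becomes $H((1-\beta)z)+H(\beta z)=Hz$. By \eqref{eq:calP}, the coefficients of $D_0z$ and $D^2z$ depend on $\xi_0$ only through $D\xi_0$, and they do so analytically. The other coefficients are analytic in $D\xi_0$ and affine in $(D_0\xi_0,D^2\xi_0)$. Hence \eqref{eq:B} follows from \eqref{eq:xi0}.

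For $s\le2L$ we have $\xi_z=\xi_0$, so $\mathcal R(z)=0$. On a cube $\mathcal Q$ with $\ell=\ell(\mathcal Q)\ge2L$, write $\mathcal P(\xi_z,U_z)=e^{\ell-L}\mathcal P(\xi_z,e^{L-\ell}U_z)$. The function $e^{L-\ell}U_0$ is bounded by $C$ in $W^{2,1}_q(\mathcal Q)$, and the increments of both arguments have norm at most $Ce^{L-\ell}\|z\|_{W^{2,1}_q(\mathcal Q)}\le C\|z\|_{Y_{1/4}}$. Taylor's formula, \eqref{eq:xi0} and \eqref{eq:restr} give
\[
\|\mathcal R(z)\|_{L^q(\mathcal Q)}\le Ce^{L-\ell}\|z\|^2_{W^{2,1}_q(\mathcal Q)}\le Ce^{L-\ell/2}\|z\|_{Y_{1/4}}^2\le C\|z\|_{Y_{1/4}}^2 .
\]
Finally, $\mathcal P(\xi,U)$ is linear in $(D_0\xi,D^2\xi,D_0U,D^2U)$, with coefficients that are continuous functions of $(D\xi,DU)$. These coefficients converge uniformly along a weakly convergent sequence. This proves the weak continuity.
\end{proof}

The right inverse loses in the exponential rate, from $\kappa$ to $1/4$. By Lemma \ref{lem:lin}, the quadratic remainder recovers this loss.

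\begin{proposition}\label{prop:inverse}
There is $\kappa=\kappa(n)\in(0,1/4)$ such that, for small $\eps$ and large $k$, there is a real linear operator $\mathcal T:L^q(K)\to W^{2,1}_q(K)$ with
\[
(H+\mathcal B)\mathcal Tg=g\quad\text{in }K,\qquad \|\mathcal Tg\|_{Y_{1/4}}\le C\|g\|_{X_\kappa}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1. The scale of mollification.} For a lifted function holomorphic in $\mathcal U_d$, let $\mathcal N_d(a)=\sup_{\eta\in\mathcal U_d}|a|_{1/4}$. Put $S=H_1+\mathcal B$, so that $H+\mathcal B=-\Delta_0+S$. For $\eps\le\nu\le1$ and $\rho+d\le R/e$, we claim that
\begin{equation}\label{eq:cauchy}
\mathcal N_d(SG_0a)\le C_0\nu\,\mathcal N_{d+1/\nu}(a),
\end{equation}
with $C_0=C_0(n)$ independent of $\nu$. Indeed, derivatives in $(s,\theta)$ up to order two are controlled by \eqref{eq:G0}. By Cauchy's inequalities, each derivative in $\eta$ gives a factor $C\nu$, and each term of $H_1$ contains such a derivative. Each term of $\mathcal B$ gives a factor $C\eps$ by \eqref{eq:B}; for the lower order terms we use the embedding $W^{2,q}\subset W^{1,\infty}$ in the variables $(s,\theta)$. This proves \eqref{eq:cauchy}. We now fix $\nu=\nu(n)$ so small that $C_0\nu e^n\le e^{-1}$.

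Take an even function $p\in C_c^\infty((-\nu,\nu)^n)$ with $p\ge0$ and $p(0)=1$. Let $\varrho$ be its inverse Fourier transform, and let
\[
\Pi z(s,\eta)=\int_{\R^n}\varrho(\eta-\tilde\eta)z(s,\tilde\eta)\,d\tilde\eta
\]
be the corresponding mollification in $\eta$. By the Paley--Wiener theorem, $\varrho$ is entire and
\begin{equation}\label{eq:PW}
|\varrho(\eta)|\le C(1+|\eta|)^{-n-1}\exp\Big(\nu\sum_j|\operatorname{Im}\eta_j|\Big).
\end{equation}

\emph{Step 2. The rough piece.} The symbol of $H+\Pi$ on $\R^{1+n}$ is
\[
i\vartheta_0+\vartheta_1^2+\dots+\vartheta_n^2+p(\vartheta_0,\vartheta_2,\dots,\vartheta_n),
\]
which never vanishes. Let $F_0\in L^1(\R^{1+n})$ be the fundamental solution of $H+1$, and let $F_1=F_0-\Pi F_0\in L^1$. Then $1-\widehat{F_1}$ is the quotient of the symbols of $H+\Pi$ and $H+1$, so it has no zeros. By Wiener's lemma, $(1-\widehat{F_1})^{-1}=1+\widehat{F_2}$ for some $F_2\in L^1$. Thus $F=F_0+F_0*F_2\in L^1$ is a real fundamental solution of $H+\Pi$.

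If $g\in X_0(\R^{1+n})$, then $z=F*g$ and $Hz=g-\Pi z$ have $X_0(\R^{1+n})$ norm at most $C\|g\|_{X_0(\R^{1+n})}$. By the interior $L^q$ estimates for the heat equation, $H+\Pi$ has a bounded right inverse from $X_0(\R^{1+n})$ to $Y_0(\R^{1+n})$. By \eqref{eq:B} and \eqref{eq:restr}, the difference
\[
e^{-\kappa s}(H+\one_K\mathcal B+\Pi)e^{\kappa s}-(H+\Pi)
\]
has norm at most $C(\kappa+\eps)$ from $Y_0(\R^{1+n})$ to $X_0(\R^{1+n})$. We fix $\kappa=\kappa(n)$ small and use a Neumann series. For $g\in L^q(K)$, extended by zero, we obtain $z_1$, linear in $g$, with
\begin{equation}\label{eq:z1}
(H+\mathcal B)z_1=g-\Pi z_1\quad\text{in }K,\qquad \|z_1\|_{Y_\kappa(\R^{1+n})}\le C\|g\|_{X_\kappa}.
\end{equation}

\emph{Step 3. The mollified piece.} Regard $g_0=\Pi z_1$ as a lifted function independent of $\theta$. By \eqref{eq:PW} and \eqref{eq:z1}, it is entire in $\eta$ and $\mathcal N_d(g_0)\le Ce^{n\nu d}\|g\|_{X_\kappa}$ for all $d>0$. Define $g_{j+1}=SG_0g_j$, and let $m=\lfloor\nu R/4\rfloor$. Since $\rho+2+m/\nu\le R/e$, we may iterate \eqref{eq:cauchy} to get
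\[
\mathcal N_2(g_j)\le(C_0\nu)^j\mathcal N_{2+j/\nu}(g_0)\le Ce^{-j}\|g\|_{X_\kappa},\qquad0\le j\le m .
\]
Let $z_2=-G_0(g_0+\dots+g_{m-1})$. Since $(H+\mathcal B)(-G_0g_j)=g_j-g_{j+1}$, we have $(H+\mathcal B)z_2=g_0-g_m$. We restrict to $\theta=\eta_2$. By \eqref{eq:G0}, \eqref{eq:restr} and \eqref{eq:z1},
\[
(H+\mathcal B)(z_1+z_2)=g-g_m\quad\text{in }K,\qquad\|z_1+z_2\|_{Y_{1/4}}\le C\|g\|_{X_\kappa}.
\]
Moreover, if $\eps^4\le\nu/2$ and $k$ is large, then
\[
\|g_m\|_{X_\kappa}\le e^{\lambda/4}\|g_m\|_{X_{1/4}}\le Ce^{(\eps^5-\nu\eps)k/4}\|g\|_{X_\kappa}\le\tfrac12\|g\|_{X_\kappa}.
\]
So the linear map $g\mapsto g-g_m$ has an inverse of norm at most $2$ on $X_\kappa$. Composing this inverse with $g\mapsto z_1+z_2$ gives $\mathcal T$.
\end{proof}

\section{Extension of the control across a sphere}\label{sec:jump}

We now glue the large solution to a bounded one and prove Theorem \ref{thm:jump}. A rigid motion and a parabolic dilation replace $f$ by $r^2f$. Hence we may assume that
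\[
x_0=0,\qquad B=B_1(e_1),\qquad B_1(0)\subset\Omega .
\]
We work on the time interval $I_k=(-1/k,1/k)$. Write $x=(x_1,x')$ and set
\[
\sigma(t,x)=k\big(x_1-|x'|^2-k^2t^2\big)+\frac\lambda2,\qquad
\mathcal O_a=\{(t,x):k^2t^2+|x|^2<a^2\}.
\]
Then $\sigma\circ\Psi_{\xi_*}=s$. For large $k$,
\begin{equation}\label{eq:sigma}
k\le|\nabla\sigma|\le2k,\qquad|P\sigma|\le3\eps k^2\qquad\text{in }\mathcal O_\eps .
\end{equation}
We shall use the sets
\begin{gather*}
\mathcal K=\{(t,x)\in\mathcal O_\eps:\ x\notin B,\ \sigma\ge1/2\},\qquad
\Sigma=\mathcal K\cap\{1\le\sigma\le2\},\\
Z=\mathcal O_\eps\cap\{\sigma\ge L\},\qquad
K'=\{(s,\eta)\in K:\ s<3\lambda/4,\ |\eta|_\infty<\rho/2\}.
\end{gather*}

Put $\delta=e^{-\kappa L/3}$. In this section $z=\mathcal Tg$ with $\|g\|_{X_\kappa}\le\delta$. By Proposition \ref{prop:inverse},
\begin{equation}\label{eq:zbound}
|z|+|Dz|\le C\delta e^{s/4}\qquad\text{in }K.
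\end{equation}
We take $L$ so large that $\delta\le\eps$. Then \eqref{eq:xi0} and \eqref{eq:pert} give
\begin{equation}\label{eq:xiz}
|D\xi_z|\le C\eps\le\tfrac12,\qquad|\xi_z-\xi_*|\le C\eps(1+s).
\end{equation}
We abbreviate $\Psi_{\xi_z}$ to $\Psi^z$. Note that $\Psi^z=\Psi^0$ for $s\le2L$. The next lemma says that these coordinates cover the uncontrolled cap $\mathcal K$.

\begin{lemma}\label{lem:geom}
We have $\Psi^z(K)\subset\mathcal O_{\eps/2}$ and $\mathcal K\subset\Psi^z(K')$. Moreover, $|\sigma\circ\Psi^z-s|\le(1+s)/10$ in $K$. In particular, at corresponding points,
\begin{equation}\label{eq:compare}
\begin{aligned}
&\sigma\ge1\ \Rightarrow\ s\ge1/2,&\qquad&\sigma\le2\ \Rightarrow\ s\le3,\\
&\sigma\ge L\ \Rightarrow\ s\ge L/2,&&\sigma\le L+1\ \Rightarrow\ s<2L .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
On $\Psi^z(K)$ we have $|kt|+|x|\le C\eps^2$, which gives the first inclusion. Write $\xi_z-\xi_*=(\tilde\xi^1,\tilde\xi')$. A direct computation gives
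\[
\sigma\circ\Psi^z=s+\tilde\xi^1-k^{-1}\big(2\eta'\cdot\tilde\xi'+|\tilde\xi'|^2\big).
\]
By \eqref{eq:xiz}, this differs from $s$ by at most $C\eps(1+s)\le(1+s)/10$.

Now let $(t,x)\in\mathcal K$. Since $x\notin B$ and $|x|<\eps$, we have $2x_1\le|x|^2$ and so $x_1\le\frac23|x'|^2$. Therefore
\[
\frac12\le\sigma\le\frac\lambda2-\frac k3\big(|x'|^2+k^2t^2\big).
\]
The point $(\bar s,\bar\eta)=(\sigma(t,x),k^2t,kx')$ is mapped to $(t,x)$ by $\Psi_{\xi_*}$. It satisfies $1/2\le\bar s\le\lambda/2$ and $|\bar\eta|\le2\eps^{5/2}k\le\rho/4$. Fix $\eta_0=k^2t$. The closed spatial ball of radius $\bar s/4$ about $(\bar s,\bar\eta')$ lies in $K'$. By \eqref{eq:xiz}, the map $(s,\eta')\mapsto kx-\xi_z(s,\eta)$ has Lipschitz constant at most $1/2$ on this ball, and it moves the center by at most $C\eps(1+\bar s)\le\bar s/8$. Hence it has a fixed point in the ball, and $\Psi^z$ maps this point to $(t,x)$.
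\end{proof}

Choose $\psi\in C_c^\infty(\mathcal O_\eps)$ with $0\le\psi\le1$, $\psi=1$ on $\mathcal O_{\eps/2}$, $|\nabla\psi|\le C_\eps$ and $|P\psi|\le C_\eps k$. Cutting off the large solution will produce an error of size $\delta k^2$ on $\Sigma$. The following lemma shows that a damping term on $Z$ keeps the effect of this error small.

\begin{lemma}\label{lem:barrier}
Let $A_1,A_2\ge0$ and $|E|\le A_1k^2\one_\Sigma+A_2$. Let $w\in W^{2,1}_q(I_k\times\Omega)$ solve
\begin{equation}\label{eq:w}
Pw+k^2\one_Zw=E,\qquad w=0\text{ on }I_k\times\partial\Omega,\qquad w(-1/k)=0 .
\end{equation}
Then $|w|\le C_\eps e^{3\eps L}A_1+2A_2/k$.
\end{lemma}

\begin{proof}
Define $b\in C^{1,1}(\R)$ as follows. Let $b=0$ on $(-\infty,1]$ and $b'(\tau)=(e^{3\eps(\tau-1)}-1)/(3\eps)$ on $[1,L]$. Let $b'$ be affine on $[L,L+1]$ and zero on $[L+1,\infty)$. Then $b''-3\eps b'=1$ on $(1,L)$, and $b,b',|b''|$ lie between $0$ and $A:=C_\eps e^{3\eps L}$. Put
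\[
\overline w=\Lambda A(2+kt)-\psi\,b(\sigma),
\]
where $\Lambda\ge6$. Then $5A\le\overline w\le3\Lambda A$, and
\[
P\overline w=\big(\Lambda Ak-bP\psi+2b'\nabla\psi\cdot\nabla\sigma\big)+\psi\big(b''|\nabla\sigma|^2-b'P\sigma\big).
\]
The first bracket is nonnegative if $\Lambda$ is large in terms of $n$ and $\eps$. By \eqref{eq:sigma}, the last term is at least $k^2\psi$ where $1<\sigma<L$, and at least $-5Ak^2\one_Z$ where $\sigma>L$. It vanishes where $\sigma<1$. Since $\psi=1$ on $\Sigma$ by Lemma \ref{lem:geom}, we get $(P+k^2\one_Z)\overline w\ge k^2\one_\Sigma$ almost everywhere. The maximum principle now gives $|w|\le A_1\overline w+A_2(t+1/k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jump}]
Fix $\eps\le\kappa/18$ so small that all the preceding results hold. It depends only on $n$ and on the constant in \eqref{eq:growth} after the dilation. Set $r_0=\eps^5/8$. Let $u_0$, $\varphi$ and $\gamma\in(0,1)$ be given, and put
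\[
N=1+\|u_0\|_\infty+\|\varphi\|_\infty,\qquad
u_*(t)=e^{(t+1/k)\Delta}u_0+\one_{\{t>0\}}e^{t\Delta}\varphi,
\]
where $e^{t\Delta}$ is the Dirichlet heat semigroup. Then $|u_*|\le N-1$. On $\mathcal O_\eps$, the gradient of the first term is at most $CN\sqrt k$, and that of the second is bounded independently of $k$. Hence $|\nabla u_*|\le k$ on $\mathcal O_\eps$ for large $k$.

\emph{Step 1. The ansatz.} Let
\[
\chi_1=\chi(\sigma-1),\qquad\chi_2=\psi\,\chi(\sigma-L).
\]
Take $\zeta\in C_c^\infty((-1,\lambda)\times(-\rho,\rho)^n)$ with $0\le\zeta\le1$ and $\zeta=1$ on $K'$. The unknowns are a function $g$ with $\|g\|_{X_\kappa}\le\delta$ and a bounded function $E$ on $I_k\times\Omega$. Let $z=\mathcal Tg$, let $w$ solve \eqref{eq:w}, and define
\[
V=U_z\circ(\Psi^z)^{-1},\qquad v=\chi_1\cdot(\zeta U_z)\circ(\Psi^z)^{-1}\qquad\text{on }\Psi^z(K).
\]
By \eqref{eq:compare}, $v$ has compact support in $\Psi^z(K)$. By Lemma \ref{lem:chain}, its extension by zero lies in $W^{2,1}_q(I_k\times\Omega)$. We set
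\begin{equation}\label{eq:ansatz}
u=(1-\chi_2)(u_*+w)+v .
\end{equation}

For $|x|\le r_0$ we have $\sigma(0,x)\ge\lambda/4>L+1$. So $\chi_2=1$ near $\{0\}\times\operatorname{supp}\varphi$, and the jump of $u_*$ at $t=0$ does not appear in $u$. With the notation $[P,\chi_j]a=aP\chi_j-2\nabla\chi_j\cdot\nabla a$, we obtain
\[
P\big((1-\chi_2)(u_*+w)\big)=(1-\chi_2)E-\Gamma,\qquad
\Gamma=(1-\chi_2)k^2\one_Zw+[P,\chi_2](u_*+w).
\]
Both $\Gamma$ and $\chi_2$ vanish outside $Z$, and $\chi_1=1$ on $Z$. By Lemma \ref{lem:geom}, $v=\chi_1V$ in a neighborhood of $\mathcal K$. Every point of $Z\cup\operatorname{supp}v$ with $x\notin B$ belongs to $\mathcal K$. Therefore, for $x\notin B$,
\begin{equation}\label{eq:resid}
Pu+f(u)=(1-\chi_2)\big(E+f(u)\big)+\one_\Sigma[P,\chi_1]V+\one_{\mathcal K}\chi_1\big(PV+\chi_2f(u)-\Gamma\big).
\end{equation}
By \eqref{eq:compare}, we also have
\begin{equation}\label{eq:deep}
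\chi_2\circ\Psi^z=1,\qquad\Gamma\circ\Psi^z=0,\qquad u\circ\Psi^z=\zeta U_z\qquad\text{for }s\ge2L .
\end{equation}

We claim that \eqref{eq:resid} vanishes if $(g,E)=(\tilde g,\tilde E)$, where
\begin{equation}\label{eq:map}
\begin{aligned}
\tilde g&=-\mathcal E-\mathcal R(z)+k^{-2}\one_{\{s\le2L+1\}}\big(\Gamma-\chi_2f(u)\big)\circ\Psi^z,\\
\tilde E&=-\one_{\{\chi_2<1\}}f(u)-\one_\Sigma[P,\chi_1]V .
\end{aligned}
\end{equation}
Since $\chi_2=0$ on $\Sigma$, the equation $E=\tilde E$ cancels the first two terms of \eqref{eq:resid}. By Lemma \ref{lem:chain}, \eqref{eq:E} and \eqref{eq:lin}, the equation $g=\tilde g$ gives
\[
(PV)\circ\Psi^z=-\one_{\{s>2L+1\}}f(U_0)+\one_{\{s\le2L+1\}}\big(\Gamma-\chi_2f(u)\big)\circ\Psi^z .
\]
On $K'\cap\{s>2L+1\}$ we have $\zeta U_z=U_0$. Thus \eqref{eq:deep} shows that $PV=\Gamma-\chi_2f(u)$ on $\Psi^z(K')\supset\mathcal K$. This proves the claim.

\emph{Step 2. An invariant set.} At points corresponding to $\Sigma$ we have $s\le3$. There \eqref{eq:zbound} gives $|U_z|+|DU_z|\le C(e^{-L}+\delta)\le C\delta$. By Lemma \ref{lem:chain} and \eqref{eq:sigma}, there is $C_2=C_2(n)$ with
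\begin{equation}\label{eq:comm}
|[P,\chi_1]V|\le C_2\delta k^2\qquad\text{on }\Sigma .
\end{equation}
Let $A_2=\max\{|f(y)|:|y|\le N+e^{L+2}\}$, which does not depend on $k$. Define
\[
\mathcal A=\big\{(g,E)\in L^q(K)\times L^q(I_k\times\Omega):\ \|g\|_{X_\kappa}\le\delta,\ \ |E|\le C_2\delta k^2\one_\Sigma+A_2\big\}.
\]
Let $(g,E)\in\mathcal A$. Since $3\eps\le\kappa/6$, Lemma \ref{lem:barrier} gives
\begin{equation}\label{eq:wsmall}
|w|\le C_\eps e^{-\kappa L/6}+2A_2/k\le\gamma/2,
\end{equation}
if we choose first $L$ and then $k$ large. For large $k$ it follows that $|Pw|\le Ck^2$. The interior gradient estimate on parabolic cylinders of radius $1/k$ yields $|\nabla w|\le Ck$ on $\mathcal O_\eps$. Hence $|\Gamma|\le CNk^2$ on $\mathcal O_{\eps/2}$. By \eqref{eq:compare}, $\Gamma\circ\Psi^z$ is supported in $\{s\ge L/2\}$, so
\[
\|k^{-2}\Gamma\circ\Psi^z\|_{X_\kappa}\le CNe^{-\kappa L/2}.
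\]

For $s\le2L+1$, inequality \eqref{eq:zbound} gives $|U_z|\le e^{L+2}$, and so $|f(u)\circ\Psi^z|\le A_2$. At a point where $\chi_2<1$, either $v=0$, or the point lies in $\Psi^z(K\cap\{s<2L\})$ by \eqref{eq:deep}. In both cases $|f(u)|\le A_2$. With \eqref{eq:comm}, this gives the required bound for $\tilde E$. By Proposition \ref{prop:ref}, \eqref{eq:restr} and Lemma \ref{lem:lin},
\[
\|\tilde g\|_{X_\kappa}\le C\delta^2+CNe^{-\kappa L/2}+Ce^{-\lambda}+A_2k^{-2}.
\]
The sum of the first two terms is at most $\delta/2$ for large $L$. The sum of the last two is then at most $\delta/2$ for large $k$. Thus \eqref{eq:map} maps $\mathcal A$ into itself.

\emph{Step 3. The fixed point.} The set $\mathcal A$ is convex, and it is compact and metrizable in the weak topology. Suppose that $(g_j,E_j)\rightharpoonup(g,E)$ in $\mathcal A$. Then $z_j\rightharpoonup z$ and $w_j\rightharpoonup w$ in $W^{2,1}_q$. Hence $z_j$, $Dz_j$, $w_j$ and $\nabla w_j$ converge uniformly, and $\mathcal R(z_j)\rightharpoonup\mathcal R(z)$ by Lemma \ref{lem:lin}. In the remaining terms of \eqref{eq:map}, the change of variables is the fixed map $\Psi^0$ where $s\le2L$, and it disappears by \eqref{eq:deep} where $s\ge2L$. Since $f$ is continuous, these terms converge uniformly. So the map \eqref{eq:map} is weakly continuous. By the Schauder--Tychonoff theorem, it has a fixed point.

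Let $u$ be the corresponding function \eqref{eq:ansatz}. The difference $u-e^{(t+1/k)\Delta}u_0$ lies in $W^{2,1}_q(I_k\times\Omega)$ and has zero initial and boundary values. Thus $u$ is bounded, and $h=Pu+f(u)$ belongs to $L^q$. By Step 1, $h$ vanishes for $x\notin B$. Since $\chi_2$ and $v$ vanish at $t=1/k$,
\[
u(1/k)=e^{(2/k)\Delta}u_0+e^{(1/k)\Delta}\varphi+w(1/k).
\]
The heat semigroup is strongly continuous on $C_0(\Omega)$. By \eqref{eq:wsmall}, we get $\|u(1/k)-u_0-\varphi\|_\infty\le\gamma$ for large $k$. A translation in time proves the theorem with $T=2/k$.
\end{proof}

\section{Global controllability from an arbitrary open set}\label{sec:global}

In this section we propagate Theorem \ref{thm:jump} through $\Omega$. Constants may now depend on $f$, on the geometry and on the trajectory under consideration. Solutions of \eqref{eq:main} are bounded solutions of the Duhamel formula. For $u_0\in L^\infty(\Omega)$ and $h\in L^q$, there is a unique maximal solution, and it takes values in $C_0(\Omega)$ for $t>0$. Since
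\[
\Big\|\int_0^te^{(t-\tau)\Delta}h(\tau)\,d\tau\Big\|_\infty\le C_T\|h\|_{L^q},\qquad 0\le t\le T,
\]
Gronwall's inequality shows that existence on $[0,T]$ is an open condition on $h\in L^q$, and that $u$ depends continuously on $h$ in the uniform norm. We refer to this fact as stability.

Let $\mathcal J$ be the set of all $\varphi\in C_0(\Omega)$ with the following property: for every $u_0\in C_0(\Omega)$ and $\gamma>0$, some $L^q$ control supported in $\omega$ steers $u_0$, in time less than $\gamma$, to within $\gamma$ of $u_0+\varphi$ in the uniform norm. The set $\mathcal J$ is closed. By concatenating controls, we see that it is also closed under addition. We call an open set $O\subset\Omega$ \emph{accessible} if $C_c^\infty(O)\subset\mathcal J$. By a partition of unity, any union of accessible sets is accessible. The set $\omega$ is accessible, as one sees by taking $h=\varphi/T$ and letting $T\to0$ in the Duhamel formula.

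\begin{lemma}\label{lem:split}
Let $O$ be accessible. Let $\bar u$ be a solution on $[0,T]$ with $\bar u(0)\in C_0(\Omega)$ and with a control $\bar h\in L^q((0,T)\times O)$ acting in $O$. For every $\gamma>0$, some $L^q$ control supported in $\omega$ steers $\bar u(0)$ to within $\gamma$ of $\bar u(T)$ in time less than $T+\gamma$.
\end{lemma}

\begin{proof}
By stability we may assume that $\bar h\in C_c^\infty((0,T)\times O)$. Let $\tau=T/m$ and $t_j=j\tau$. For small $\tau$, the uncontrolled flow $\mathcal S_\tau$ is defined on the ball of radius $\|\bar u\|_\infty+1$ in $C_0(\Omega)$, and it has Lipschitz constant at most $e^{C\tau}$ there. The Duhamel formula gives
\[
\|\bar u(t_{j+1})-\mathcal S_\tau\bar u(t_j)-\tau\bar h(t_j)\|_\infty\le C\tau^2 .
\]
Start from $\bar u(0)$. At step $j$, let the state evolve freely for time $\tau$. Then add $\tau\bar h(t_j)\in\mathcal J$, with error and duration at most $\tau^2$. Let $d_j$ be the distance between the state after $j$ steps and $\bar u(t_j)$. As long as $d_j\le1$, we have $d_{j+1}\le e^{C\tau}d_j+C\tau^2$. For large $m$, it follows that $d_j\le C\tau$ for all $j\le m$. The total time is at most $T+T\tau$.
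\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Let $O$ be the union of all accessible sets, and suppose that $O\ne\Omega$. Since $\Omega$ is connected, there is $x_*\in\Omega\cap\partial O$. Choose $\bar x\in O$ with $3|\bar x-x_*|<\operatorname{dist}(x_*,\partial\Omega)$, and let $r=\operatorname{dist}(\bar x,\R^n\setminus O)$. Then $B_r(\bar x)\subset O$ and $B_{2r}(\bar x)\subset\Omega$, and there is a point $x_0\in\partial B_r(\bar x)\setminus O$. By Theorem \ref{thm:jump} and Lemma \ref{lem:split}, the ball $B_{r_0}(x_0)$ is accessible. This contradicts $x_0\notin O$. Hence $O=\Omega$ and $\mathcal J=C_0(\Omega)$. In other words, any state in $C_0(\Omega)$ can be steered arbitrarily close to any other in arbitrarily short time.

It remains to arrive at the prescribed time $T$. After a short free evolution, the state lies in $C_0(\Omega)$. Choose $\tau>0$ such that every free solution starting within $\gamma/4$ of $u_1$ stays within $\gamma/2$ of $u_1$ for time $2\tau$. Steer the state to within $\gamma/4$ of $u_1$ before time $T$. If the remaining time is at most $2\tau$, finish with $h=0$. Otherwise, take $h=0$ for time $\tau$, return to within $\gamma/4$ of $u_1$ in time less than $\tau$, and repeat. After finitely many steps we obtain $h\in L^q((0,T)\times\omega)$ with $\|u(T)-u_1\|_\infty\le\gamma/2$. By stability, a bounded control close to $h$ in $L^q$ has the required property.
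\end{proof}

For the corollary we need the classical local result. A proof for locally Lipschitz $f$ is recalled in the Appendix.

\begin{lemma}\label{lem:local}
Let $\bar u$ be a bounded solution of \eqref{eq:main} on $[0,T]$ with a bounded control $\bar h$. There is $\gamma>0$ such that every $u_0$ with $\|u_0-\bar u(0)\|_\infty\le\gamma$ can be steered to $\bar u(T)$ at time $T$ by a bounded control, along a bounded solution.
\end{lemma}

\begin{proof}[Proof of Corollary \ref{cor:null}]
Let $\gamma$ be given by Lemma \ref{lem:local} on $[T/2,T]$. Since $\bar u(T/2)\in C_0(\Omega)$, Theorem \ref{thm:approx} provides a control on $(0,T/2)$ with $\|u(T/2)-\bar u(T/2)\|_\infty\le\gamma$. On $(T/2,T)$ we use the control from Lemma \ref{lem:local}. If $f(0)=0$, we may take $\bar u=0$.
\end{proof}

\section{Appendix}

We give here the proofs of Lemmas \ref{lem:chain}, \ref{lem:green} and \ref{lem:local}.

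\begin{proof}[Proof of Lemma \ref{lem:chain}]
The time slices of $K$ are convex and $|D\xi|\le1/2$. So $\Psi_\xi$ is injective and continuous, and hence a homeomorphism onto an open set. By scaling we may take $k=1$ in the definition of $\Psi_\xi$. If $\xi$ and $U$ are smooth, differentiating $U=V\circ\Psi_\xi$ gives
\[
DU=J^T\nabla V,\qquad D_0U=\partial_tV+\nabla V\cdot D_0\xi,\qquad D^2U=J^T(\nabla^2V)J+\nabla V\cdot D^2\xi .
\]
Contracting the last identity with $(a_{ij})$, we find $H_\xi U=PV+\nabla V\cdot H_\xi\xi$, as claimed. In general, we mollify $\xi$ and $U$ on compact subsets of $K$. The approximations converge in $W^{2,1}_q$, and their spatial gradients converge uniformly. By the three identities, the corresponding functions $V$ are locally bounded in $W^{2,1}_q$, and the identities pass to the weak limit.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:green}]
Extend $g$ by zero to $\R\times\mathbb T$ and write $g=\sum_jg_j(s)e^{ij\theta}$. Define
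\[
G_0g=\int_{-\infty}^s(s-s')g_0(s')\,ds'-\sum_{j\ne0}\frac{e^{ij\theta}}{2|j|}\int_\R e^{-|j||s-s'|}g_j(s')\,ds' .
\]
Then $\Delta_0G_0g=g$. Let $j_0=1$, or let $j_0=2$ and $g_{\pm1}=0$. If $1/4\le\mu\le j_0-1/2$, then the Parseval and Minkowski inequalities give, for all real $s$,
\[
\|G_0g(s)\|_{L^2(\mathbb T)}\le\int_\R\big((s-s')_++e^{-j_0|s-s'|}\big)\|g(s')\|_{L^2(\mathbb T)}\,ds'\le Ce^{\mu s}|g|_\mu .
\]
The interior $W^{2,q}$ estimate for $\Delta_0$ on $(\ell-1,\ell+2)\times\mathbb T$ then yields
\begin{equation}\label{eq:G0gen}
|G_0g|_{\mu,2}\le C|g|_\mu .
\end{equation}
The case $j_0=1$, $\mu=1/4$ is \eqref{eq:G0}.

To define $G$, write $g=\ee\cdot\mathbf a(s)+g^\perp$, where $\mathbf a=(a_1,a_2,0,\dots,0)$ and $g^\perp$ has no modes $j=\pm1$. Set
\[
Gg=\mathbf m(s)+e^{-s}G_0(e^sg^\perp)\,\ee,\qquad
\mathbf m'(s)=\int_0^se^{-2(s-s')}\mathbf a(s')\,ds',\qquad\mathbf m(0)=0 .
\]
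Since $e^s\ee$ is harmonic and $\ee\cdot\ee=1$, we have
\[
e^{-s}\Delta_0(e^s\ee\cdot Gg)=\ee\cdot(\mathbf m''+2\mathbf m')+g^\perp=g .
\]
Let $0\le\mu\le1/2$. We apply \eqref{eq:G0gen} with $j_0=2$ and with $1+\mu$ in place of $\mu$. It bounds the second term of $Gg$ by $C|g|_\mu$ in the norm $|\cdot|_{\mu,2}$, which also controls that term and its gradient in $|\cdot|_{\mu,\infty}$. For the first term, we have $|\mathbf m'(s)|\le Ce^{\mu s}|g|_\mu$ and $\mathbf m''=\mathbf a-2\mathbf m'$. Integration gives $|\mathbf m(s)|\le C\min\{s,\mu^{-1}\}e^{\mu s}|g|_\mu$. This proves \eqref{eq:G}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
We use the following linear result from \cite[Section 3]{FZ00}. If $\|a\|_{L^\infty((0,T)\times\Omega)}\le A$ and $v_0\in L^2(\Omega)$, then there is $h$ with $\|h\|_\infty\le C(\Omega,\omega,T,A)\|v_0\|_{L^2}$ such that the Dirichlet solution of $Pv+av=h\one_\omega$, $v(0)=v_0$, satisfies $v(T)=0$.

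Let $v_0=u_0-\bar u(0)$. Put $F(t,x,y)=f(\bar u(t,x)+\hat y)-f(\bar u(t,x))$, where $\hat y$ is the point of $[-1,1]$ nearest to $y$. Then $|F|\le A|y|$ for some $A$. The functions $a_j=yF/(y^2+j^{-2})$ are continuous in $y$, and they satisfy $|a_j|\le A$ and $|ya_j-F|\le A/j$.

To $\tilde v\in L^2((0,T)\times\Omega)$ we associate the set of all Dirichlet solutions of
\[
Pv+a_j(t,x,\tilde v)v=h\one_\omega,\qquad v(0)=v_0,\qquad v(T)=0,\qquad\|h\|_\infty\le C\gamma .
\]
By the linear result, this set is nonempty for a suitable $C$ independent of $j$, $\tilde v$ and $\gamma$. It is convex. By the energy estimate and the Aubin--Lions lemma, it lies in a compact subset of $L^2$ independent of $j$ and $\tilde v$, and the set-valued map has closed graph. Kakutani's theorem gives a fixed point $v_j$ with control $h_j$. By the maximum principle, $|v_j|\le C'\gamma\le1$ for small $\gamma$.

Along a subsequence, $v_j\to v$ in $L^2$ and $h_j\to h$ weakly-$*$ in $L^\infty$. The limit satisfies $Pv+F(t,x,v)=h\one_\omega$, $v(0)=v_0$, $v(T)=0$ and $|v|\le1$. Therefore $u=\bar u+v$ solves \eqref{eq:main} with the control $\bar h+h$, and $u(T)=\bar u(T)$.
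\end{proof}

\end{document}
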